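# Failure of the large deviation principle for quantum spin systems in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a classical Gibbs state, the spatial average of every local observable satisfies a large deviation principle (LDP). The same holds for quantum spin chains. We show that it is false for quantum spins in every dimension $d\ge2$. Every non-tracial KMS state of a translation-invariant finite-range interaction, at any temperature, has a local observable for which the LDP fails. This includes faithful product states. We also construct an interaction with a unique KMS state in which the LDP fails for a one-site observable.

## 1. The problem and the results

Let $\mathfrak A$ be the quasi-local algebra of spins $\mathbb C^q$, $q\ge2$, on $\mathbb Z^d$, with local algebras $\mathfrak A_X$ and translations $\tau_x$. An *interaction* $\Phi$ is always translation invariant and of finite range. It defines Hamiltonians $H_X=\sum_{Z\subset X}\Phi(Z)$, partition functions $\mathcal Z_X=\operatorname{Tr}e^{-\beta H_X}$, and a dynamics $\alpha_t$. We call $\Phi$ *nontrivial* if this dynamics is not the identity. Otherwise the only KMS state is the tracial state $\operatorname{tr}$.

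For a KMS state $\omega$ and a local self-adjoint $A$, put
$$
\Lambda_L=\{0,\dots,L-1\}^d,\qquad S_L=\sum_{x\in\Lambda_L}\tau_x(A),\qquad F_L(t)=L^{-d}\log\omega(e^{tS_L}).
$$
The quantum large deviation problem asks whether the spectral distributions of $S_L/L^d$ in the state $\omega$ satisfy an LDP with speed $L^d$. These distributions have uniformly bounded support. By Varadhan's lemma, an LDP with any rate function, convex or not, therefore forces $F_L(t)$ to converge for every real $t$.

### Previous results

For classical Gibbs states the LDP always holds [La, FO, Ol]. For quantum spins the following is known.

- **High temperature.** Netočný and Redig [NR] proved the LDP for one-site observables. Lenci and Rey-Bellet [LR] proved, for general $A$, that $F_L(t)$ converges when $|t|$ is small.
- **Dimension one.** Following the upper bounds of [LR, HMO], Ogata [Og] proved the LDP for all local observables at all temperatures.
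- **Decoupled states.** Ogata and Rey-Bellet [OR] proved it for all local observables in the tracial state, and for classical observables, including one-site ones, in asymptotically decoupled states. They left open the general problem for $d\ge2$, and whether every KMS state is asymptotically decoupled.
- **Low temperature.** De Roeck, Maes, Netočný and Schütz [DMNS] treated certain one-site observables in a class of gapped systems.

Recently Pettinari [Pe] disproved the weak Gibbs conjecture, and Wesle [We] disproved the regularity conjecture (see [JPT] for these notions). Their theorems show that, in particular models outside the high-temperature regime, the restriction of $\omega$ to a cube differs exponentially from the finite-volume Gibbs state. They do not decide whether an LDP holds.

### New results

**Theorem 1.** *Let $d\ge2$, let $\Phi$ be any nontrivial interaction, and let $\beta>0$. There are $c,C>0$ with the following property. For every sufficiently large integer $\ell$ there is a local self-adjoint $A$ such that, for every $\beta$-KMS state $\omega$ and every $L\ge\ell^2$,*
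$$
\omega\big(\mathbf 1(S_L\ge L^d/2)\big)\ge e^{-CL^d/\ell}\qquad\text{if }\ell\mid L, \tag{1}
$$
$$
\omega(e^{cS_L})\le e^{CL^d/\ell}\qquad\text{if }\ell\nmid L. \tag{2}
$$
*Thus $\limsup_L F_L(c)\ge c/2-C/\ell$ and $\liminf_L F_L(c)\le C/\ell$. For $\ell>4C/c$ the LDP fails.*

The observable in Theorem 1 contains a discrete gradient, through which $S_L$ detects the faces of the cube. The next theorem shows that the LDP can fail without any such boundary term.

**Theorem 2.** *Let $d\ge2$ and $q=41$. There are an interaction and a one-site observable $A$ with spectrum $\{-1,0,1\}$ such that, for every $\beta\ge1$, the $\beta$-KMS state is unique and, at $t=8000\beta$,*
$$
\limsup_{k\to\infty}F_{3\cdot2^k}(t)\le 3200\beta+1<4000\beta-424\le\liminf_{k\to\infty}F_{2^k}(t).
$$
*In particular the LDP fails.*

Both theorems also give failure along centered cubes. In Theorem 1, take $\ell$ odd and note that translates of KMS states are KMS. In Theorem 2, $F_{L+1}(t)-F_L(t)=O(1/L)$, so the oscillation persists along every arithmetic progression.

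**Corollary 3.**

1. *A KMS state satisfies the LDP for all local observables if and only if $d=1$ or the state is tracial.*
2. *For $d\ge2$, a unique KMS state need not be asymptotically decoupled in the sense of [OR].*
3. *For $d\ge2$, there is a spin-$\frac12$ interaction whose finite-volume Gibbs states, with free boundary conditions, violate the LDP for the magnetization $\sum_x\sigma^z_x$.*

*Proof.* Part 1 combines Theorem 1 with the results of [Og, OR] quoted above. Part 2 follows from Theorem 2 and [OR].

For part 3, apply Theorem 1 to $\Phi(\{x\})=\sigma^z_x$. Let $X$ be a cube of side $r+1$ supporting $A$, and define $\Psi(X+x)=-c\,\tau_x(A)$. Then
$$
\operatorname{Tr}\big(e^{-H_{\Lambda_L}(\Psi)}e^{-\beta\sum_{x\in\Lambda_L}\sigma_x^z}\big)=(2\cosh\beta)^{L^d}\,\omega(e^{cS_{L-r}}).
$$
The right side has no exponential growth rate, whereas the partition function of $\Psi$ has one. ∎

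### Method

The starting point is an idea of Benoist, Bruneau, Jakšić, Panati and Pillet [BBJPP, §2.5], used there for large deviations of entropy production in time. They continue a perturbation cocycle analytically by its Dyson series. The norm of the continued cocycle then compares two states on all positive operators, and hence on exponentially rare events. Related imaginary-time estimates appear in [LR, AKL].

For a thermal state this comparison needs a continuation to imaginary time $\beta/2$, which is generally unavailable when $d\ge2$. Lemma 4 needs only a short continuation, at the price of a power of the probability. It lets us treat an arbitrary KMS state as if it were a classical measure on large blocks: it bounds the probability of excited blocks, and it rules out destructive interference.

On these blocks we run a constrained dynamics on trees. As in [Pe, We], Bouch's branching idea [Bo] lets it change a macroscopic region at only exponential cost. To destroy the limit we must also *forbid* this change for other cube sizes. The difficulty is that sparse defects cost almost nothing on the large deviation scale, so no arrangement of defects may be able to trigger the change. Lemma 8 provides this.

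## 2. Two estimates for KMS states

Let $\omega$ be a $\beta$-KMS state. It is faithful, since $\mathfrak A$ is simple. For local $a$, write $[H,a]$ for $[H_X,a]$ with $X$ large. We use three standard facts.

- **Short-time analyticity** ([BR, Theorem 6.2.4] and its proof). There are $s,C_1>0$, depending only on $\Phi$, such that $t\mapsto\alpha_t(a)$ extends analytically to $|\operatorname{Im}z|<2s$ for every local $a$, and $\|\alpha_z(\Phi(Z))\|\le C_1\|\Phi(Z)\|$ for $|\operatorname{Im}z|\le s$.
- **The KMS condition.** The function $\omega(a\alpha_t(b))$ has a bounded continuous extension to $0\le\operatorname{Im}z\le\beta$, analytic inside, with value $\omega(\alpha_t(b)a)$ at $t+i\beta$.
- **Energy–entropy balance** [BR, Theorem 5.3.15]. For local $a\neq0$,
$$
\beta\,\omega(a^*[H,a])\ge\omega(a^*a)\log\frac{\omega(a^*a)}{\omega(aa^*)}. \tag{3}
$$

Put $\vartheta=s/(\beta+s)$.

**Lemma 4 (cocycle comparison).** *Let $Y_1,\dots,Y_n$ be disjoint finite sets with union $Y$, and let $H_0=\sum_iH_{Y_i}$. Let $w$ be the sum of $\|\Phi(Z)\|$ over the sets $Z$ that meet $Y$ and lie in no $Y_i$. For every $u\in\mathfrak A_Y$ with $\|u\|\le1$ and every projection $Q\in\mathfrak A$,*
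$$
\omega(u^*Qu)\le\Big(e^{2sC_1w}\,\|e^{sH_0}ue^{-sH_0}\|\Big)^{1-\vartheta}\,\omega(Q)^{\vartheta/2}.
$$

*Proof.* Let $W$ be the sum of the terms counted in $w$. Let $\Gamma_t$ be the cocycle solving $\Gamma_t'=i\alpha_t(W)\Gamma_t$ with $\Gamma_0=1$. It is the limit of $e^{itH_X}e^{-it(H_X-W)}$ as $X\uparrow\mathbb Z^d$, so
$$
\alpha_t(u)=\Gamma_t\,e^{itH_0}ue^{-itH_0}\,\Gamma_t^{-1}.
$$
The Dyson series continue $\Gamma_t^{\pm1}$ to $|\operatorname{Im}z|<2s$ and give $\|\Gamma_{-is}^{\pm1}\|\le e^{sC_1w}$. Hence, for real $t$,
$$
\|\alpha_{t-is}(u)\|=\|\alpha_{-is}(u)\|\le M:=e^{2sC_1w}\|e^{sH_0}ue^{-sH_0}\|.
$$
By the KMS condition, $G(z)=\omega(u^*Q\,\alpha_z(u))$ extends to a bounded continuous function on $-s\le\operatorname{Im}z\le\beta$, analytic inside. On the lower edge $|G|\le M$. On the upper edge, Cauchy–Schwarz gives $|G(t+i\beta)|=|\omega(\alpha_t(u)u^*Q)|\le\omega(Q)^{1/2}$. Apply the three-lines theorem at $z=0$. ∎

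The next bound is a form of an inequality of Hiai and Petz [HP].

**Lemma 5.** *Let $Y$ be finite, and let $w_Y$ be the sum of $\|\Phi(Z)\|$ over the sets $Z$ meeting both $Y$ and its complement. For every unit vector $\psi$ of the spins in $Y$,*
$$
\omega(|\psi\rangle\langle\psi|)\ge \mathcal Z_Y^{-1}\,e^{-\beta\langle\psi,H_Y\psi\rangle-2\beta w_Y}.
$$

*Proof.* Let $\rho=\sum_jp_j|\phi_j\rangle\langle\phi_j|$ be the density matrix of $\omega$ on $Y$, with entropy $S(\rho)$. Sum (3) over $a_j=|\psi\rangle\langle\phi_j|$. Since $\sum_j a_j^*a_j=1$, this gives
$$
\beta\big(\langle\psi,H_Y\psi\rangle-\omega(H_Y)+2w_Y\big)\ge-S(\rho)-\log\omega(|\psi\rangle\langle\psi|).
$$
Now use the variational inequality $S(\rho)-\beta\omega(H_Y)\le\log\mathcal Z_Y$. ∎

## 3. A clock on trees

We work on a disjoint union of copies of $\mathbb Z^2$, called *sheets*. The *neighbors* of a site are the eight surrounding sites of its sheet.

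A *pattern* is a finite set $V$ of *occupied* sites, each carrying an arrow, west or south. All other sites are *vacant*. A pattern defines a rooted forest on $V$:

- if the west and south neighbors of $v$ are both occupied, the arrow at $v$ selects its parent;
- if exactly one of them is occupied, that one is the parent;
- if neither is occupied, $v$ is a root.

A *tree* means a connected component of this forest. Let $n_v$ be the number of descendants of $v$, including $v$. Call $v\in V$ *regular* if no $2\times2$ square containing $v$ has exactly three occupied sites.

**Lemma 6.** *A tree whose vertices are all regular is a rectangle, and every site outside it that is horizontally or vertically adjacent to it is vacant.*

*Proof.* Put the root at $(0,0)$. Take $a,b$ maximal such that $(i,0)$ and $(0,j)$ are occupied for $0\le i<a$ and $0\le j<b$.

The site $(0,-1)$ is vacant. Suppose $(i,0)$ is in the tree, $(i,-1)$ is vacant, and $i+1<a$. Regularity makes $(i+1,-1)$ vacant, so $(i+1,0)$ is a child of $(i,0)$. Thus the bottom row lies in the tree and the sites below it are vacant. The same argument applies to the left column.

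Next use induction on $i+j$, for $1\le i<a$ and $1\le j<b$. The sites $(i-1,j)$, $(i,j-1)$ and $(i-1,j-1)$ lie in the tree. By regularity $(i,j)$ is occupied, and its parent is in the tree.

Finally, $(a,0)$ is vacant, so regularity shows successively that $(a,j)$ is vacant for $0\le j<b$. Likewise $(i,b)$ is vacant for $0\le i<a$. ∎

The next lemma is a directed version of Bouch's trees [Bo].

**Lemma 7.** *If $b\le a\le3b$, the arrows on an isolated $a\times b$ rectangle can be chosen so that $\prod_vn_v\le e^{16ab}$.*

*Proof.* Put the root at $(0,0)$. Let $\nu$ be the 2-adic valuation, with $\nu(0)=\infty$. Point $(i,j)$ west if $\nu(i)\le\nu(j)$, and south otherwise. This agrees with the forced parents on the axes.

The *level* $\max(\nu(i),\nu(j))$ does not decrease from child to parent. The descendants of a vertex $v$ of finite level $k$ therefore form a connected set avoiding the lines $i\in2^{k+1}\mathbb Z$ and $j\in2^{k+1}\mathbb Z$. Hence $n_v\le4^{k+1}$. There are at most $2ab\,2^{-k}$ vertices of level $k$.

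There are at most $4b$ vertices on the axes, and each has $\log n_v\le2\log a\le a$. So
$$
\sum_v\log n_v\le2ab\log4\sum_{k\ge0}(k+1)2^{-k}+4ab=(8\log4+4)ab\le16ab. \qquad∎
$$

Now give each vertex a *height* $h_v\in\{0,1,2,3,4\}$. A *move at $v$* changes $h_v$ by $\pm1$, so it exchanges an even value with an odd value.

> A move at $v$ is permitted if the parent of $v$, when there is one, has that even height, and all children of $v$ have that odd height.

This is a reversible form of the broadcast-and-echo protocol on trees [Se]. Let $T_v$ be the $0$–$1$ matrix of permitted moves at $v$, acting on $\ell^2(\{0,\dots,4\}^V)$. It is symmetric, satisfies $\|T_v\|\le2$, and depends only on $v$ and its neighbors.

Given coefficients $\gamma_v\in[-1,1]$, call $v$ *mobile* if $\gamma_v\ne0$. Write $h\sim h'$ if $h$ and $h'$ are joined by a sequence of permitted moves at mobile vertices.

**Lemma 8 (all or nothing).** *If $h\sim h'$, $h_v=0$ and $h'_v=4$, then every vertex of the tree containing $v$ is mobile.*

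*Proof.* Fix a sequence of moves from $h$ to $h'$. A vertex that takes both values $0$ and $4$ performs moves $0\leftrightarrow1$ and $3\leftrightarrow4$. At those moments its parent has heights $0$ and $4$, respectively. By induction, the root takes the values $0$ and $4$, and hence also $1$ and $3$.

A vertex that takes both values $1$ and $3$ performs moves $1\leftrightarrow2$ and $2\leftrightarrow3$. At those moments each of its children has heights $1$ and $3$, respectively. By induction from the root, every vertex of the tree moves. ∎

Write $\mathbf j$ for the configuration with all heights equal to $j$.

**Lemma 9.** *Let $D$ be a real function of the heights, viewed as a diagonal matrix. Let $K=D+\sum_v\gamma_vT_v$, and let $n$ be the number of mobile vertices.*

**(a)** *Put $\bar D(h)=\max_{h'\sim h}D(h')$. Then $e^{tK}\le e^{2tn}e^{t\bar D}$ for $t\ge0$.*

**(b)** *Suppose that all $\gamma_v=1$ and $\prod_vn_v\le e^{16n}$. Suppose that $D_*-Jn\le D\le D_*$ with $J>0$, and that $D_*$ is attained at $\mathbf 0$ or at $\mathbf 4$. Then, for $t\ge8/J$ and $j\in\{0,4\}$,*
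$$
\langle\mathbf j|e^{tK}|\mathbf j\rangle\ge\exp\big(tD_*-8(17+\log J)n\big).
$$

*Proof.* (a) The matrix $K$ is block diagonal with respect to the classes of $\sim$. On each block $\bar D$ is a scalar and $K\le\bar D+2n$.

(b) Put $T=\sum_vT_v$. We can pass from constant height $i$ to constant height $i+1$ by moving each vertex once. If $i$ is even, every order in which children precede parents is permitted. If $i$ is odd, every order in which parents precede children is permitted. In either case there are $n!/\prod_vn_v$ such orders, by the hook formula for forests [Kn]. The $n$-th Taylor term therefore shows that the corresponding entry of $e^{T/J}$ is at least $J^{-n}e^{-16n}$.

By the Trotter formula, $e^{rK}$ dominates both $e^{r(D_*-Jn)}e^{rT}$ and $e^{rD}$ entrywise, for $r\ge0$. So each entry of $e^{K/J}$ between consecutive constant configurations is at least $e^{D_*/J-(17+\log J)n}$.

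Make the round trip between $\mathbf 0$ and $\mathbf 4$ in eight steps of duration $1/J$. Spend the remaining time $t-8/J$ at the configuration where $D=D_*$. Multiplying these entries gives the bound. ∎

## 4. Proof of Theorem 1

Throughout this section $\ell$ is large and $L\ge\ell^2$. Constants in $O(\cdot)$ depend only on $d,q,\Phi,\beta$.

### 4.1 Low and high energy subspaces

Subtracting constants, we may assume $\operatorname{tr}\Phi(Z)=0$ for all $Z$. We first show that the pressure $p=\lim_L L^{-d}\log\mathcal Z_{\Lambda_L}$ exceeds $\log q$.

Choose a local $b$ with $[H,b]\ne0$, and put $b'=[H,b]^*$. For large $X$,
$$
\operatorname{tr}(H_X[b,b'])=\operatorname{tr}([H,b]\,b')\ne0.
$$
Rescaling the real or imaginary part of $[b,b']$ gives a local self-adjoint $a$ with $\operatorname{tr}a=0$, $\|a\|\le1$ and $\delta:=\sum_Z\operatorname{tr}(a\Phi(Z))>0$.

Place translates $a_1,\dots,a_n$ of $a$ in $\Lambda_L$ at a fixed positive density, with supports farther than the interaction range from each other and from the boundary. Consider the state with density $\prod_i(1-\varepsilon a_i)$ relative to $\operatorname{tr}$. Its energy is $-n\varepsilon\delta$. Its entropy is at least $L^d\log q-n\varepsilon^2$, because $x\log x\le x^2-x$. For small $\varepsilon>0$ the variational inequality gives $p>\log q$. Write
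$$
p-\log q=3\beta\kappa,\qquad\kappa>0.
$$

Let $B=\{0,\dots,\ell\}^d$. The *depth* of $y\in B$ is $\min_i\min(y_i,\ell-y_i)$. Put $o=(2,\dots,2)$, and let the *core* $Y$ consist of the sites of depth at least $2$ other than $o$. Define
$$
P=\mathbf 1(H_Y\le-2\kappa\ell^d),\qquad P'=\mathbf 1(H_Y\ge-\kappa\ell^d).
$$
We have $\log\mathcal Z_Y=p\ell^d+o(\ell^d)$ and $\operatorname{Tr}((1-P)e^{-\beta H_Y})\le q^{\ell^d}e^{2\beta\kappa\ell^d}$. Hence
$$
\operatorname{Tr}(Pe^{-\beta H_Y})\ge\mathcal Z_Y/2. \tag{4}
$$
Also $\operatorname{tr}H_Y^2=O(\ell^d)$, so Chebyshev's inequality gives $\operatorname{tr}P'\to1$. Since $PP'=0$, it follows that $\operatorname{rank}P'\ge4\operatorname{rank}P$.

Choose partial isometries $u_1,\dots,u_4\in\mathfrak A_Y$ with initial projection $P$ and mutually orthogonal ranges inside the range of $P'$. Put $u_0=P$. Then $u_h^*u_{h'}=\delta_{hh'}P$ for $0\le h,h'\le4$, and
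$$
\|e^{sH_Y}u_h^*e^{-sH_Y}\|\le\|e^{sH_Y}P\|\,\|P'e^{-sH_Y}\|\le e^{-s\kappa\ell^d}\qquad(h\ge1). \tag{5}
$$

### 4.2 Encoding patterns and heights

Fix orthonormal one-site vectors $|0\rangle,|1\rangle$. Let the *marker* $M$ be the projection requiring $|0\rangle$ at all sites of depth $0$ and $|1\rangle$ at all sites of depth $1$. Then
$$
M\,\tau_z(M)=0\qquad\text{for }0<|z|_\infty<\ell. \tag{6}
$$
Indeed, by symmetry we may assume that all $z_i\ge0$ and $z_1\ge1$. As $d\ge2$, the site $(z_1,\ell-1,\dots,\ell-1)$ has depth $1$ in $B$ and depth $0$ in $B+z$.

If instead $|z|_\infty\ge\ell$, the blocks $B$ and $B+z$ share only sites of depth $0$ in both.

For $a\in\{0,1\}$ and $0\le h,h'\le4$, define
$$
E^{x,a}_{hh'}=\tau_x\big(M\,|a\rangle\langle a|_o\,u_hu_{h'}^*\big),\qquad E^x_{hh'}=E^{x,0}_{hh'}+E^{x,1}_{hh'},\qquad N_x=\sum_hE^x_{hh}.
$$
For each $x$, the $E^x_{hh'}$ are matrix units with unit $N_x$. Operators belonging to distinct sites $x,y$ commute. Indeed, if $|x-y|_\infty<\ell$, their products vanish by (6). Otherwise they overlap only at sites where both act as $|0\rangle\langle0|$.

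We read $N_x$ as "$x$ is occupied", $a$ as the arrow at $x$, and $h$ as its height. The sheets are the cosets of $\ell(\mathbb Ze_1+\mathbb Ze_2)$ in $\mathbb Z^d$.

Put $\Lambda^+=\{-\ell,\dots,L+\ell\}^d$. Each pattern $\eta$ with occupied set $V\subset\Lambda^+$ has a projection $\Pi_\eta$, specifying all occupations and arrows in $\Lambda^+$. These projections sum to $1$. On the range of a nonzero $\Pi_\eta$, the operators $E^x_{hh'}$, $x\in V$, generate a copy of the full matrix algebra of $\ell^2(\{0,\dots,4\}^V)$. We may therefore apply Section 3 one pattern at a time.

The move matrix at $x$ becomes a local operator $T_x$, set to zero when $x$ is vacant. Let $R_x$ be the projection "$x$ is occupied and regular". Define
$$
G_x=R_x\,(N_{x+\ell e_1}-N_{x-\ell e_1})\,T_x,
$$
$$
A=\ell^dE^0_{44}+R_0N_{-\ell e_1}N_{\ell e_1}T_0+G_0-G_{e_1}.
$$
This operator is local and self-adjoint. In $S_L$ the last two terms telescope to the faces $\Sigma_0$ and $\Sigma_L$, where $\Sigma_i=\{i\}\times\{0,\dots,L-1\}^{d-1}$.

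The operator $S_L$ commutes with each $\Pi_\eta$, and on its range it acts as
$$
K=D+\sum_{x\in V}\gamma_xT_x,\qquad D(h)=\ell^d\,\#\{x\in V\cap\Lambda_L:h_x=4\}.
$$
Here $\gamma_x=0$ if $x$ is not regular. For regular $x$:

| Occupied horizontal neighbors of $x$ | $\gamma_x$ |
|---|---|
| west and east | $\mathbf 1_{\Lambda_L}(x)$ |
| east only | $\mathbf 1_{\Sigma_0}(x)-\mathbf 1_{\Sigma_L}(x)$ |
| west only | $\mathbf 1_{\Sigma_L}(x)-\mathbf 1_{\Sigma_0}(x)$ |
| neither | $0$ |

Mobile vertices lie in $\{0,\dots,L\}^d$, so all their neighbors lie in $\Lambda^+$. By (6), there are at most $(L/\ell+1)^d$ of them when $\Pi_\eta\neq0$.

### 4.3 The upper bound when $\ell\nmid L$

No tree can consist entirely of mobile vertices. Otherwise Lemma 6 would make it an isolated rectangle. By the table, the two ends of its bottom row would be distinct and would both have first coordinate in $\{0,L\}$. They lie in one sheet, which forces $\ell\mid L$.

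By Lemma 8, a vertex of height $0$ therefore cannot reach height $4$. Hence
$$
\bar D(h)\le\ell^d\,\#\{x\in V\cap\Lambda_L:h_x\ne0\}.
$$
Put $N'_x=\sum_{h\ge1}E^x_{hh}$; these are commuting projections. Lemma 9(a) gives, for every $c>0$,
$$
e^{cS_L}\le e^{2c(L/\ell+1)^d}\prod_{x\in\Lambda_L}\big(1+e^{c\ell^d}N'_x\big). \tag{7}
$$

Let $I\subset\Lambda_L$. The product $\prod_{x\in I}N'_x$ vanishes unless the points of $I$ are at mutual distance at least $\ell$. In that case the cores $Y+x$ are disjoint, and
$$
\prod_{x\in I}N'_x\le\sum_{h\in\{1,\dots,4\}^I}u(h)^*u(h),\qquad u(h)=\prod_{x\in I}\tau_x(u_{h_x}^*).
$$
Apply Lemma 4 to these cores with $Q=1$. Here $w=O(|I|\ell^{d-1})$, so (5) yields
$$
\omega\Big(\prod_{x\in I}N'_x\Big)\le\Big(4\,e^{-(1-\vartheta)s\kappa\ell^d+O(\ell^{d-1})}\Big)^{|I|}\le e^{-2c\ell^d|I|},\qquad c:=\tfrac13(1-\vartheta)s\kappa.
$$
Expanding the product in (7), we obtain
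$$
\omega(e^{cS_L})\le e^{2c(L/\ell+1)^d}\big(1+e^{-c\ell^d}\big)^{L^d}\le e^{O(L^d/\ell)}.
$$
This proves (2).

### 4.4 The lower bound when $L=m\ell$

Let $\eta$ be the pattern with
$$
V=\ell\cdot\big(\{0,\dots,m\}\times\{0,\dots,m-1\}^{d-1}\big),\qquad n=|V|\le2(L/\ell)^d,
$$
and with the arrows of Lemma 7 in each sheet. By the table, all $\gamma_x=1$.

Put $P_x=\tau_x(P)$, $\bar P=\prod_{x\in V}P_x$ and $H_0=\sum_{x\in V}H_{Y+x}$. Since $P_xN_x=N_xP_x=E^x_{00}$, the operator $\Pi=\bar P\,\Pi_\eta=\Pi_\eta\bar P$ is the projection "pattern $\eta$, all heights $0$". Let $Q=\mathbf 1(S_L\ge L^d/2)$.

**Step 1: the weight of $Q$ in the configuration $\mathbf 0$.** We have $\Pi Q\Pi=\mu\Pi$, where $\mu=\langle\mathbf 0|\mathbf 1(K\ge L^d/2)|\mathbf 0\rangle$.

Apply Lemma 9(b) with $D_*=L^d$, $J=\ell^d$ and $t=1/\ell$. Write $y=L^d/\ell$. Since $d\ge2$, we have $8(17+d\log\ell)n\le y/4$ for large $\ell$. Also $K\le L^d+2n\le2L^d$. Therefore
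$$
e^{3y/4}\le\langle\mathbf 0|e^{K/\ell}|\mathbf 0\rangle\le e^{y/2}+\mu e^{2y}.
$$
As $y$ is large, this gives
$$
\mu\ge e^{-2L^d/\ell}. \tag{8}
$$

**Step 2: the probability of $\Pi$.** The cube $\Lambda'=\{-\ell,\dots,L+2\ell\}^d$ contains all blocks $B+x$ with $x\in\Lambda^+$. Consider vectors $\psi=\xi\otimes\bigotimes_{x\in V}\psi_x$ on $\Lambda'$. Each $\psi_x$ runs through an orthonormal eigenbasis of $H_{Y+x}$ in the range of $P_x$. The fixed product vector $\xi$ writes the markers and arrows of $\eta$, and equals $|0\rangle$ outside the blocks of $V$.

In these vectors every $z\in\Lambda^+\setminus V$ is vacant. If $z$ is at distance less than $\ell$ from $V$, this follows from (6). Otherwise the depth-one sites of $B+z$ lie outside all blocks of $V$ and carry $|0\rangle$. So the vectors $\psi$ are orthonormal and lie in the range of $\Pi$.

Since $L\ge\ell^2$, only $O(L^d/\ell)$ sites of $\Lambda'$ lie outside the cores. Moreover $\|H_{\Lambda'}-H_0\|$ and $w_{\Lambda'}$ are $O(L^d/\ell)$. In particular $\mathcal Z_{\Lambda'}\le e^{O(L^d/\ell)}\mathcal Z_Y^n$. Summing Lemma 5 over $\psi$ and using (4), we get
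$$
\omega(\Pi)\ge e^{-O(L^d/\ell)}\left(\frac{\operatorname{Tr}(Pe^{-\beta H_Y})}{\mathcal Z_Y}\right)^{n}\ge e^{-O(L^d/\ell)}. \tag{9}
$$

**Step 3: removing interference.** The state $\omega$ need not be diagonal in the heights, so we cannot simply multiply (8) and (9). Put $\mathcal N=\sum_{x\in V}(1-P_x)$ and $U_\theta=e^{i\theta\mathcal N}$.

The average of $U_\theta^*QU_\theta$ over $\theta$ is the sum of the compressions of $Q$ to the eigenspaces of $\mathcal N$. The projection onto the zero eigenspace is $\bar P$, and $Q$ commutes with $\Pi_\eta$. Hence
$$
\frac1{2\pi}\int_0^{2\pi}U_\theta^*QU_\theta\,d\theta\ \ge\ \bar PQ\bar P\ \ge\ \Pi Q\Pi=\mu\Pi.
$$
Each $U_\theta$ is supported on the cores and commutes with $H_0$. Lemma 4, with $w=O(n\ell^{d-1})=O(L^d/\ell)$, now gives
$$
\mu\,\omega(\Pi)\le e^{O(L^d/\ell)}\,\omega(Q)^{\vartheta/2}.
$$
Together with (8) and (9), this proves (1) and completes the proof of Theorem 1. ∎

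## 5. Proof of Theorem 2

We now put the clock into the Hamiltonian. Local rules will allow it to run only on rectangles whose size is tied to a power of two.

### 5.1 The model

The sheets are the planes parallel to $e_1,e_2$. The one-site basis consists of a vacant state and $40$ occupied states. An occupied state specifies an arrow, a bit $\epsilon\in\{0,1\}$, a sign $\sigma\in\{+1,-1\}$ and a height. Patterns now include the bits and signs.

Denote the west, east, south and north neighbors of $v$ by $\mathrm W,\mathrm E,\mathrm S,\mathrm N$. An occupied site $v$ is *good* if it is regular and satisfies these rules.

1. If $\mathrm W$ or $\mathrm S$ is vacant, then $\epsilon_v=1$. Otherwise $\epsilon_v=\epsilon_{\mathrm W}+\epsilon_{\mathrm S}\bmod2$.
2. If $\mathrm N$ is occupied, then $\sigma_v=\sigma_{\mathrm N}$.
3. If $\mathrm N$ is vacant, then one of the following holds:
   - $\mathrm W$ is vacant, $\mathrm E$ is occupied, and $\sigma_v=+$;
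   - $\mathrm W$ and $\mathrm E$ are occupied, and $(\sigma_{\mathrm W},\sigma_v,\epsilon_v)\in\{(+,+,0),(+,-,1),(-,-,0)\}$;
   - $\mathrm W$ is occupied, $\mathrm E$ is vacant, and $(\sigma_{\mathrm W},\sigma_v,\epsilon_v)=(-,-,1)$.

**Lemma 10.** *A tree of good vertices is a rectangle. Each of its rows consists of $m$ plus signs followed by more than $m$ minus signs, where $m$ is a power of two. Conversely, if $m$ is a power of two, an isolated $(2m+1)\times m$ rectangle with any arrows can be labelled so that all vertices are good and exactly the first $m$ columns have sign $+$.*

*Proof.* By Lemma 6 the tree is a rectangle. Write its number of rows as $b=mb'$, with $m$ a power of two and $b'$ odd. By rule 1, the bottom row has all bits $1$, and each further row consists of the partial sums of the previous one. So the bits of the top row are the initial coefficients of
$$
(1-z)^{-b}=(1-z^m)^{-b'}=1+z^m+O(z^{2m})\quad\text{in }\mathbb F_2[[z]].
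$$
By rule 3, the top row consists of plus signs followed by minus signs. Its bits equal $1$ at exactly three distinct sites: the first site, the first minus site, and the last site. Their positions are therefore $0$, $m$, and at least $2m$. Rule 2 copies the signs to the other rows.

For the converse take $b=m$. The series is then $\sum_jz^{jm}$, and the stated signs satisfy rules 2 and 3. ∎

Let $N_x$, $N'_x$ and $R_x$ be the projections "occupied", "occupied with nonzero height" and "good". Put $g=2000$. The interaction assigns to the $3\times3$ square centered at $x$ the term
$$
\phi_x=gN_x+4gN'_x-R_xT_x\ \ge\ (g-2)N_x\ \ge\ 0.
$$
Each term conserves the pattern and vanishes when $x$ is vacant. The mobile vertices are the good ones.

The observable $A$ is diagonal. It equals $+1$ on states with sign $+$ and height $4$, equals $-1$ on all states with sign $-$, and equals $0$ otherwise.

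### 5.2 The KMS state

Let $\omega$ be any $\beta$-KMS state, with $\beta\ge1$. For finite $X$, let $\partial X$ be the set of neighbors of $X$ outside $X$. Let $O_X$ and $N_X$ be the projections "all of $X$ is vacant" and "all of $X$ is occupied". Let $H^X\in\mathfrak A_X$ be $\sum_{x\in X}\phi_x$ evaluated with $\partial X$ vacant.

**Vacant contours decouple.** The projection $O_{\partial X}$ is conserved. On its range the terms centered in $\partial X$ vanish. The terms centered outside $X\cup\partial X$ do not meet $X$. Hence, for $a\in\mathfrak A_X$,
$$
\alpha_t(aO_{\partial X})=e^{itH^X}ae^{-itH^X}O_{\partial X}.
$$
So $a\mapsto\omega(aO_{\partial X})$ is a KMS functional on a matrix algebra, and is a multiple of the Gibbs state of $H^X$. Since $H^X$ annihilates the vacant vector,
$$
\omega(aO_{\partial X})=\omega(O_{X\cup\partial X})\,\operatorname{Tr}(ae^{-\beta H^X}). \tag{10}
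$$

**Occupied clusters are finite.** Let $\chi_j$ run through the $40^{|X|}$ fully occupied basis vectors on $X$. Sum (3) over $a_j=|\text{vacant}_X\rangle\langle\chi_j|$, noting that $\sum_ja_j^*a_j=N_X$.

Each $a_j$ lowers the on-site energy by at least $g|X|$. The move terms meeting $X$ have total norm at most $18|X|$ and commute with $N_X$. So the left side of the sum is at most $-\beta(g-36)|X|\,\omega(N_X)$. By $\omega(a_ja_j^*)\le1$ and convexity, the right side is at least $\omega(N_X)\log(40^{-|X|}\omega(N_X))$. Thus
$$
\omega(N_X)\le\lambda^{|X|},\qquad\lambda=40e^{-\beta(g-36)}. \tag{11}
$$
Connectedness now refers to the eight-neighbor graph. At most $64^n$ connected sets of size $n$ contain a given site. So (11) implies that all occupied clusters are almost surely finite, for the probability measure that $\omega$ induces on basis configurations.

**Uniqueness.** We use the disagreement argument of [vdB]. Let $\omega,\omega'$ be two KMS states. Under $\omega\otimes\omega'$, call a site *busy* if it is occupied in at least one copy. By (11), all of $X$ is busy with probability at most $(2\lambda)^{|X|}$, so busy clusters are almost surely finite.

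Fix a finite $\Lambda$ and $a\in\mathfrak A_\Lambda$. Let $\mathcal X$ be the union of $\Lambda$ and those components of busy sites in $\mathbb Z^d\setminus\Lambda$ that have a neighbor in $\Lambda$. For each possible value $X$, the event $\{\mathcal X=X\}$ is the projection $f_X\,(O_{\partial X}\otimes O_{\partial X})$, where $f_X$ says that all of $X\setminus\Lambda$ is busy.

The projection $f_X$ is symmetric in the two copies. By (10), the expectation of $(a\otimes1-1\otimes a)\mathbf 1(\mathcal X=X)$ therefore vanishes. Summing over $X$ gives $\omega(a)=\omega'(a)$.

### 5.3 The upper bound for $L=3\cdot2^k$

Let $t=4g\beta=8000\beta$. Decompose according to the union $X$ of the occupied clusters that meet $\Lambda_L$. By (10),
$$
\omega(e^{tS_L})\le\sum_X\operatorname{Tr}\big(N_X\,e^{tS^X}e^{-\beta H^X}\big),\qquad S^X=\sum_{x\in X\cap\Lambda_L}\tau_x(A). \tag{12}
$$
The sum runs over the finite sets all of whose components meet $\Lambda_L$.

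Each trace is a sum of $40^{|X|}$ diagonal entries. Fix one, given by a pattern on $X$ and heights $h$. Write $|h|$ for the number of nonzero heights. Lemma 9(a), with $D(h)=-4g|h|$, provides $h'\sim h$ such that
$$
\langle h|e^{-\beta H^X}|h\rangle\le\exp\big(-\beta(g-2)|X|-t|h'|\big).
$$
In a tree that is not entirely good, $h_x=4$ implies $h'_x\ne0$, by Lemma 8. These trees together contribute at most $|h'|$ to $S^X$. In the remaining trees we use $\tau_x(A)\le\sigma_x$. So the diagonal entry is at most
$$
\exp\Big(-\beta(0.1g-2)|X|+\beta g\sum_{r}\Big[4\sum_{x\in r\cap\Lambda_L}\sigma_x-0.9|r|\Big]\Big), \tag{13}
$$
where $r$ runs over the rows of the entirely good trees.

By Lemma 10, every nonempty final segment of such a row has negative sign sum. So the bracket in (13) can be positive only if $r$ meets $\Lambda_L$ and also contains a site with $x_1=L$. The rows are disjoint, so at most $L^{d-1}$ of them do this.

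For a row with $m$ plus signs, the bracket is at most $4\min(m,L)-1.8m$. Since $L=3\cdot2^k$ and $m$ is a power of two, either $m\le2L/3$ or $m\ge4L/3$. In both cases
$$
4\min(m,L)-1.8m\le1.6L.
$$

Put $\lambda'=40e^{-\beta(0.1g-2)}\le1/128$. Assign each component of $X$ to its lexicographically first site in $\Lambda_L$. Then (12) and (13) give
$$
\omega(e^{tS_L})\le e^{1.6\beta gL^d}\Big(1+\sum_{n\ge1}(64\lambda')^n\Big)^{L^d}\le e^{1.6\beta gL^d}\,2^{L^d}.
$$
Hence $F_{3\cdot2^k}(t)\le3200\beta+1$.

### 5.4 The lower bound for $L=2^k$

Let $X=\{0,\dots,2L\}\times\{0,\dots,L-1\}^{d-1}$, so that $n=|X|=(2+o(1))L^d$. In each sheet use the arrows of Lemma 7 and the labels of Lemma 10 with $m=L$. When $\partial X$ is vacant, all vertices are good, and the sites with sign $+$ are exactly those of $\Lambda_L$. If all heights are $4$, then $S_L=L^d$.

Keep only this event. Apply (10), and then Lemma 9(b) at time $\beta$ with $D(h)=-4g|h|$, $D_*=0$ and $J=4g$. Since $8(17+\log8000)<208$,
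$$
\omega(e^{tS_L})\ge e^{4g\beta L^d}\,\omega(O_{X\cup\partial X})\,e^{-\beta gn}\,e^{-208n}.
$$
All interaction terms are nonnegative and annihilate the vacant vector. Lemma 5 therefore gives
$$
\omega(O_{X\cup\partial X})\ge41^{-n}e^{-O(L^{d-1})}.
$$
Consequently
$$
\liminf_{k\to\infty}F_{2^k}(t)\ge2g\beta-416-2\log41\ge4000\beta-424.
$$
This completes the proof of Theorem 2. ∎
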